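# The braid group acts on the homotopy category of every Kac–Moody 2-category

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Murata's reflection functors for quiver Hecke algebras to autoequivalences of the bounded homotopy category of the whole Kac–Moody 2-category. These autoequivalences form a coherent action of the braid group. The result holds for every symmetrizable Cartan matrix, every field and every choice of parameters. The proof also gives the braid relations for Rickard complexes in all types.

## 1. Introduction

Fix a field $\Bbbk$, a symmetrizable generalized Cartan matrix $(a_{ij})_{i,j\in I}$ with $I$ finite, and homogeneous quiver Hecke parameters $Q_{ij}$. Let $R(\beta)$ be the quiver Hecke algebras. Let $\mathcal U$ be the graded, idempotent complete Kac–Moody 2-category, and put $\mathcal K=K^b(\mathcal U)$. Write $W$ for the Weyl group, $\mathrm{Br}$ for its braid group, and $T_i$ for Lusztig's symmetry $T'_{i,-1}$. Put $\lambda_i=\langle h_i,\lambda\rangle$, $d_i=(\alpha_i,\alpha_i)/2$ and $q_i=q^{d_i}$.

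### Previous results

Let ${}_iR$ and $R_i$ be the quotients of $R$ by the idempotents of words beginning, respectively ending, with $i$. Murata [Mu, Theorem 1.4.1] constructs monoidal equivalences
$$S_i:{}_iR\text{-gMod}\to R_i\text{-gMod}.$$
They categorify the restriction of $T_i$ to a subalgebra of $U_q^-$. He proves the braid relations as natural isomorphisms on the subcategories where both sides are defined. Kashiwara–Kim–Oh–Park [KKOP] independently constructed such equivalences. Earlier geometric constructions are due to Kato [Ka] and McNamara [Mc1].

Murata describes the categorification of $T_i$ on the homotopy category of $\mathcal U$ as a major open problem. The known results towards it are as follows.

- Rickard complexes give equivalences on integrable 2-representations [CR, R2]. Rouquier conjectured their braid relations [R2, Conjecture 5.19], and Cautis–Kamnitzer [CK] proved them in simply-laced type.
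- In simply-laced type, Abram–Lamberto-Egan–Lauda–Rose [ALLR] lift $T_i$ to a 2-functor from $\mathcal U$ to its homotopy category.
- Vera [V1, V2, V3] proves that the Rickard complex is invertible, studies its commutation with Chevalley generators, and categorifies the adjoint action and the higher Serre relations.
- McNamara [Mc2] takes a lift of the braid action as his starting point and derives a description of reflection functors from it.

### The result

Let $\iota$ be the faithful monoidal functor sending $R(\beta)e(\nu)$ to the word $F_\nu=F_{\nu_1}\cdots F_{\nu_l}$.

**Theorem.**

**(a)** For each $i$ there is an exact 2-autoequivalence $\mathcal T_i$ of $\mathcal K$, acting by $s_i$ on weights and by $T_i$ on the Grothendieck group. For $j\ne i$ and $n=-a_{ij}$,
$$\mathcal T_i(E_i1_\lambda)\simeq q_i^{\lambda_i+2}F_i[1],\qquad \mathcal T_i(F_i1_\lambda)\simeq q_i^{-\lambda_i}E_i[-1],$$
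$$\mathcal T_i(F_j)\simeq\big[q_i^nF_jF_i^{(n)}\to\cdots\to q_iF_i^{(n-1)}F_jF_i\to F_i^{(n)}F_j\big],$$
with the last term in degree $0$.

**(b)** The $\mathcal T_i$ extend to a coherent action of $\mathrm{Br}$. That is, there are 2-functors $\mathcal T_b$ for $b\in\mathrm{Br}$ and isomorphisms $\mathcal T_b\mathcal T_{b'}\cong\mathcal T_{bb'}$ that respect horizontal composition and satisfy associativity.

**(c)** For every integrable 2-representation $\mathcal V$, the Rickard complexes extend to a coherent action $b\mapsto\Theta_b$ of $\mathrm{Br}$ on $K^b(\mathcal V)$. Moreover $\Theta_bX\cong\mathcal T_b(X)\Theta_b$ naturally in $X\in\mathcal K$.

**(d)** At every weight, $\mathcal T_i\circ\iota\cong\iota\circ S_i$ naturally on finitely generated graded projective ${}_iR$-modules.

Since $S_i$ is determined by its restriction to projectives, (d) says that $\mathcal T_i$ extends $S_i$. To my knowledge, (a)–(c) are new outside simply-laced type, and the coherence statements and (d) are new in all types.

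The individual formulas of §4 have precedents in [CK, HRW, V1, V2, V3]; we prove them in the form needed. Murata's equivalence $S_i$ is an input, but his braid relations are not. We do not assert that the isomorphism in (d) respects his particular monoidal constraint.

## 2. Conventions and standard facts

All maps are homogeneous, and powers of $q$ are usually suppressed. We set $\mathrm{HOM}(X,Y)_m=\mathrm{Hom}(q^mX,Y)$, and $\mathrm{HOM}^*$ also includes all cohomological shifts. Thick subcategories are closed under $q^{\pm1}$. We use the following facts from [KL, R2, Br, We, Du]; see also [Mu, §2.6].

**(U1)** The HOM spaces of $\mathcal U$ are bounded below and finite-dimensional in each degree. Hence $\mathcal U$ and $\mathcal K$ are Krull–Schmidt. The ring $\Pi=\mathrm{END}(1_\lambda)$ is polynomial on generators of positive degree, and
$$\mathrm{END}\Big(\bigoplus_{\nu\in I^\beta}F_\nu1_\lambda\Big)=R(\beta)\otimes\Pi .$$
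The same holds for words in the $E_i$. The Grothendieck group of $\mathcal U$ is the integral modified quantum group.

**(U2)** $E_i$ and $F_i$ are biadjoint up to shift. The sideways crossing $E_iF_k\to F_kE_i$ is the mate of the crossing $F_kF_i\to F_iF_k$. It is invertible for $k\ne i$. For $k=i$ it is split injective or split surjective, with complement a sum of shifts of $1_\lambda$. If $\lambda_i=-m\le0$, the cups $1_\lambda\to F_iE_i1_\lambda$ with $0,\dots,m-1$ dots embed a complement.

**(U3)** If $a-r\ge\lambda_i$, then
$$F_i^{(a)}E_i^{(r)}1_\lambda\cong\bigoplus_k\begin{bmatrix}a-r-\lambda_i\\k\end{bmatrix}_{q_i}E_i^{(r-k)}F_i^{(a-k)}1_\lambda .$$
The same holds with $E,F$ exchanged and $\lambda_i$ negated. For $G=F_i^{(a)}1_\lambda$ and $G^*=E_i^{(a)}$, the cup and cap $1_\lambda\to G^*G\to1_\lambda$ each have degree $d_ia(a-\lambda_i)$. For $G=E_i^{(a)}1_\lambda$ the degree is $d_ia(a+\lambda_i)$.

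**(U4)** Given a total order on $I$, the polynomial representation is a faithful monoidal functor $\mathrm{Pol}$ from projective $R$-modules to graded vector spaces. Equal colours cross by divided differences. For $j<k$, the crossing $F_jF_k\to F_kF_j$ permutes the variables, and the opposite crossing also multiplies by $Q_{jk}$.

The longest nil-Hecke element identifies the joint cokernel of the crossings on $F_i^a$ with their joint kernel. This object is $F_i^{(a)}$. The projections give associative *merges*, and the inclusions give coassociative *splits*.

The functor $\mathrm{Pol}$ identifies projective $R(a\alpha_i)$-modules with free modules over the symmetric polynomials. Splits become inclusions, and the merge $F_i^{(a)}F_i\to F_i^{(a+1)}$ becomes
$$g\longmapsto\sum_{k=1}^{a+1}\frac{g(x_1,\dots,\widehat{x_k},\dots,x_{a+1};x_k)}{\prod_{l\ne k}(x_k-x_l)}. \tag{1}$$
Merging from the other side gives the same formula up to sign. All this applies to $E_i$, with strands numbered from right to left.

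A 2-representation is *integrable* if all $E_i,F_i$ act locally nilpotently. By (U2) and the categorical Serre relations, it suffices to check this on a generating object.

## 3. A completion of $\mathcal K$

Rickard complexes are infinite, so we need a 2-category in which they can be composed. For $\mathfrak{sl}_2$, related approximations by integrable 2-representations appear in [BL, V1].

Let $G^*$ be biadjoint to $G$ up to shift, and let $c\in\mathrm{END}(G)$. By the zigzag identities, any composite $X\to YG\xrightarrow{Yc}YG\to Z$ equals
$$X\xrightarrow{\rm cup}XG^*G\xrightarrow{\,g\,c\,}ZG^*G\xrightarrow{\rm cap}Z, \tag{2}$$
where $g:XG^*\to Y\to ZG^*$ is the composite of the two mates.

Let $\mathcal L_N$ be the quotient of $\mathcal U1_\lambda$ by the left ideal generated by the $N$-th powers of the dots on all $E_i1_\lambda$ and $F_i1_\lambda$. Let $v_N$ be the image of $1_\lambda$. The cyclotomic nil-Hecke algebra of level $N$ on $N+1$ strands vanishes. Thus $E_i^{N+1}v_N=F_i^{N+1}v_N=0$, and $\mathcal L_N$ is integrable.

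**Lemma 3.1.** For fixed $X,Z$, the surjection $\mathrm{Hom}(X,Z)\to\mathrm{Hom}(Xv_N,Zv_N)$ is bijective for large $N$.

*Proof.* The kernel is spanned by degree zero maps (2), where $G$ is one of the finitely many $E_i1_\lambda,F_i1_\lambda$ and $c$ is the $N$-th power of the dot. Since $\mathrm{HOM}(XG^*,ZG^*)$ is bounded below, $g=0$ for large $N$. ∎

Call a countable family $(X_a)$ of 1-morphisms $\lambda\to\mu$ *null* if, for every object $v$ of every integrable 2-representation, $X_av=0$ for almost all $a$. If $(X_a)$ and $(Y_b)$ are composable null families, then $(X_aY_b)$ is null.

A morphism between null families is an arbitrary matrix of degree zero 2-morphisms. Each entry $\sum_b g_{cb}f_{ba}$ of a matrix product has finitely many nonzero terms. Indeed, choose $N$ as in Lemma 3.1 for its source and target; almost all the intermediate 1-morphisms kill $v_N$. Associativity and the interchange law can likewise be checked on the $v_N$, where all sums are finite.

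Let $\widehat{\mathcal K}$ be the homotopy 2-category of complexes whose terms, taken over all cohomological degrees together, form a null family. Its Hom categories are triangulated and contain those of $\mathcal K$ as thick subcategories. It acts on $K^b(\mathcal V)$ for every integrable $\mathcal V$.

**Proposition 3.2.** We have
$$\mathrm{Hom}_{\widehat{\mathcal K}}(C,D)=\varprojlim_N\mathrm{Hom}_{K^b(\mathcal L_N)}(Cv_N,Dv_N).$$
In particular, a morphism is invertible, or a complex is contractible, if this holds on every $v_N$.

*Proof.* By Lemma 3.1, the Hom complex from $C$ to $D$ is the inverse limit of the Hom complexes from $Cv_N$ to $Dv_N$. These are finite-dimensional, so the limit commutes with cohomology. ∎

## 4. Conjugation by Rickard complexes

Fix $i$ and write $E=E_i$, $F=F_i$. For a polynomial $g(z)$, define
$$\partial_g:F^{(a)}E^{(r)}\to F^{(a)}FEE^{(r)}\to F^{(a+1)}E^{(r+1)}$$
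by inserting a cup carrying $g(\text{dot})$ and merging on both sides.

We have $\partial_g^2=0$. To see this, insert $1=\tau x_2-x_1\tau$ on the two new $F$-strands. The first term is killed by the merge of the $F$'s. In the second, $\tau$ commutes with $g(x_1)g(x_2)$, slides around the cups, and is killed by the merge of the $E$'s. It follows that the $\partial_g$ anticommute.

Let $C_d$ be the complex with $F^{(d+r)}E^{(r)}$ in degree $r$ and differential $\partial_1$. Negative divided powers are zero. Its terms form a null family. The Rickard complex is
$$\Theta_i1_\lambda=C_{\lambda_i}1_\lambda,\qquad \Theta_i^r=q_i^{-r}F^{(\lambda_i+r)}E^{(r)}.$$

By [CR] and [R2, Theorem 5.18], $\Theta=\Theta_i$ is an equivalence on $K^b(\mathcal V)$ for every integrable $\mathcal V$. Its Euler characteristic is Lusztig's operator $T_i$. The termwise adjoint complex is also null. Its unit and counit are morphisms in $\widehat{\mathcal K}$, and they are invertible by Proposition 3.2. Thus
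$$\mathcal T(X)=\mathcal T_i(X):=\Theta_iX\Theta_i^{-1}$$
is an exact 2-autoequivalence of $\widehat{\mathcal K}$.

**Lemma 4.1.** An invertible complex in $\widehat{\mathcal K}$ with the same terms as $\Theta1_\lambda$ is isomorphic to $\Theta1_\lambda$.

*Proof.* Put $a=\lambda_i+r$ and $b=\lambda_i+s$. By (U3), $F^{(b)}E^{(s)}1_\lambda\cong E^{(s)}F^{(b)}1_\lambda$. Adjunction gives
$$\mathrm{HOM}(F^{(a)}E^{(r)},F^{(b)}E^{(s)})\cong q_i^{ar+bs}\,\mathrm{HOM}(F^{(s)}F^{(a)},F^{(b)}F^{(r)}).$$
By (U1), the lowest component is one-dimensional, of degree $d_i(ar+bs-as-br)=d_i(r-s)^2$. So $\mathrm{End}(\Theta^r)$ and $\mathrm{Hom}(\Theta^r,\Theta^{r+1})$ are one-dimensional, while $\mathrm{Hom}(\Theta^{r+1},\Theta^r)=0$.

An invertible complex has endomorphism ring $\mathrm{End}(1_\lambda)=\Bbbk$. Hence no differential between nonzero terms vanishes. Rescaling the terms identifies any two such complexes. ∎

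### Two exact sequences

Let $\Gamma$ be a graded polynomial ring and $f\in\Gamma[z]$ monic. Let $C_d^f$ have terms $F^{(d+r)}E^{(r)}\otimes\Gamma$, understood as formal direct sums, and differential $\partial_f$. For a new variable $x$, there are termwise split exact sequences
$$0\to C_d^f[x]\to C_d^{(z-x)f}\to FC_{d-1}^f\to0, \tag{3}$$
$$0\to C_d^f[x]\to C_d^{(z-x)f}\to C_{d+1}^fE[-1]\to0. \tag{4}$$

In (3), the first map is multiplication by $\prod_{k=1}^a(x_k-x)$ on $F^{(a)}[x]$. The second is the split $F^{(a)}\to FF^{(a-1)}$, with $x$ acting as $x_1$. Termwise exactness is the standard presentation
$$\Bbbk[x_1,\dots,x_a]^{\mathfrak S_1\times\mathfrak S_{a-1}}=\Bbbk[x_1,\dots,x_a]^{\mathfrak S_a}[x]\Big/\prod_k(x_k-x).$$

The first map is a chain map because merges commute with symmetric polynomials. For the second, insert $x_k-x$ in the $k$-th summand of (1) and set $x=x_1$. The summand $k=1$ vanishes, and the others give the merge that omits strand $1$. Sequence (4) is the same construction on the $E$-strands.

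**Proposition 4.2.** If $d>\lambda_i$, then $C_d1_\lambda\simeq0$.

*Proof.* By Proposition 3.2 we may work in $K^b(\mathcal V)$ with $\mathcal V$ integrable, adjoining formal direct sums where needed. Let $u$ have $i$-weight $-m$ and satisfy $Fu\simeq0$. We claim that
$$F^tC^f_{s-t}E^su\simeq0\qquad\text{if }\deg_zf+s+t<m. \tag{5}$$
Sequences (3) and (4) lower $t$ and $s$, respectively, while raising $\deg_z f$ by at most one. So we may assume $s=t=0$.

Let $V=\Bbbk[z]_{<m}$, and consider
$$\psi_r:\textstyle\bigwedge^rV\otimes1\to F^{(r)}E^{(r)},\qquad g_1\wedge\dots\wedge g_r\mapsto\partial_{g_1}\cdots\partial_{g_r},$$
at the weight of $u$. Work modulo the left ideal generated by the object $F$.

By adjunction and (U1), $\mathrm{HOM}(1,F^{(r)}E^{(r)})$ is spanned over $\Pi$ by products of maps $\partial_g$, because merges kill crossings. By (U2), the factor applied first can be taken with $g\in V$. By anticommutativity, all factors can. Therefore $\mathrm{HOM}(1,\psi_r)$ is onto.

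By (U3), the source and target of $\psi_r$ are both sums of $\binom mr$ shifts of $1$. Since $\mathrm{END}(1)$ is commutative, $\psi_r$ is invertible in the quotient. Consequently
$$C_0^fu\simeq\big(\textstyle\bigwedge^\bullet V\otimes\Gamma,\ f\wedge-\big)\otimes u .$$
This is contractible, since $f$ belongs to a $\Gamma$-basis of $V\otimes\Gamma$. This proves (5).

Now suppose that $E^su$ has weight $\lambda$, and put $t=s-d$. By (U2), $C_dE^su$ vanishes if $t<0$, and otherwise lies in the thick subcategory generated by $E^tu$. The inequality $d>\lambda_i=2s-m$ says that $s+t<m$. So (5) gives $\mathrm{HOM}^*(E^tu,C_dE^su)=0$. Hence $C_dE^su\simeq0$.

We finish with the detection argument of [R2, §5]. Every nonzero complex $w$ receives a nonzero map from some $E^su$ with $Fu\simeq0$: take $u=F^sw\not\simeq0$ with $s$ maximal. Thus the right adjoint of $C_d1_\lambda$ vanishes, and so does $C_d1_\lambda$. ∎

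**Proposition 4.3.** There are isomorphisms $\mathcal T(E)\simeq F[1]$ and $\mathcal T(F)\simeq E[-1]$ that intertwine the dots.

*Proof.* Take $d=\lambda_i+1$ and $M\ge\max(0,d)$. Let $D_M\subset C_d^{z-x}1_\lambda$ be the subcomplex whose $r$-th term has $x$-degree less than $r+M$. It belongs to $\widehat{\mathcal K}$.

Sequences (3) and (4) restrict to termwise split surjections
$$F\Theta1_\lambda\longleftarrow D_M\longrightarrow\Theta E1_\lambda[-1].$$
Their kernels are sums of $M-d$ and $M$ copies of $C_d1_\lambda$. So both maps are invertible, by Proposition 4.2.

Both maps commute with the inclusion $D_M\subset D_{M+1}$, and both carry $x:D_M\to D_{M+1}$ to the dot. This proves the first assertion. Taking adjoints gives the second. ∎

### Commuting with $F_j$

Fix $j\ne i$ and put $n=-a_{ij}$. Let $A_a$ be the complex with $F^{(p)}F_jF^{(s)}$ in degree $-s$, where $p+s=a$. Its differential $\delta'$ splits a strand from $F^{(s)}$, crosses it over $F_j$, and merges it into $F^{(p)}$.

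Similarly, let $\mathrm{Kos}_a$ have terms $F^{(s)}F^{(b)}$ with $s+b=a$. Its differential $\delta''$ moves a strand from the first factor to the second. Both differentials square to zero, since a double split factors through a crossing and a double merge kills crossings.

**Lemma 4.4.** $A_a$ is contractible for $a>n$, and $\mathrm{Kos}_a$ is contractible for $a>0$.

*Proof.* Use $\mathrm{Pol}$ with $j<i$. Let $y$ be the variable of $F_j$. Write a partially symmetric polynomial as a function $g(X)$ of the set $X\subset\{x_1,\dots,x_a\}$ of variables in $F^{(p)}$. Then
$$(\delta'g)(X)=\sum_{w\in X}\frac{g(X\setminus w)}{\prod_{w'\in X\setminus w}(w-w')}.$$
Put $\omega(z)=z^{a-1-n}Q_{ij}(z,y)$, and define
$$(hg)(X)=\sum_{z\notin X}\frac{\omega(z)\,g(X\cup z)}{\prod_{z'\notin X\cup z}(z-z')}.$$
Up to sign, $h$ is the diagram that moves a strand carrying $a-1-n$ dots back across $F_j$.

In $h\delta'+\delta'h$, the terms involving $g((X\cup z)\setminus w)$ cancel in pairs. What remains is multiplication by
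$$\sum_{k=1}^a\frac{\omega(x_k)}{\prod_{l\ne k}(x_k-x_l)}.$$
By Lagrange interpolation this is the leading coefficient of $\omega$, a nonzero scalar. For $\mathrm{Kos}_a$, let $X$ be the variables of $F^{(b)}$ and take $\omega=z^{a-1}$. ∎

**Proposition 4.5.** $\mathcal T(F_j)\simeq A_n$, compatibly with the dot on $F_j$.

*Proof.* Put $d=\lambda_i+n$. Sideways crossings identify $\Theta F_j1_\lambda$ with the complex having terms $F^{(d+r)}F_jE^{(r)}$. Its differential inserts a cup to the right of $F_j$, crosses the new $F$ over $F_j$, and merges.

Consider the complex in $\widehat{\mathcal K}$
$$\Omega=\bigoplus_{p+s+b-r=d}F^{(p)}F_jF^{(s)}F^{(b)}E^{(r)}1_\lambda .$$
The displayed term lies in degree $r-s$, and the differential is $\delta'+(-1)^s(\delta''+\partial_1)$. The three unsigned operators commute, by associativity of merges and coassociativity of splits. So the differential squares to zero.

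On the terms with $s=0$, cross $F^{(b)}$ over $F_j$ and merge. This gives a chain map $\Omega\to\Theta F_j$. For fixed $r$, filter by $p$. The graded pieces are $F^{(p)}F_j\,\mathrm{Kos}_{d+r-p}\,E^{(r)}$. They are contractible except when $p=d+r$, and that piece maps isomorphically. All filtrations are finite on each $v_N$, so $\Omega\simeq\Theta F_j$.

Now filter $\Omega$ by $a=p+s$. The graded pieces are $A_aC_{d-a}1_\lambda$. They are contractible for $a>n$ by Lemma 4.4, and for $a<n$ by Proposition 4.2. We obtain isomorphisms
$$\Theta F_j\longleftarrow\Omega\longleftarrow\Omega_{\le n}\longrightarrow A_n\Theta,$$
all of which commute with the dot on $F_j$. ∎

Taking adjoints shows that $\mathcal T(E_j)\in\mathcal K$. Hence $\mathcal T(\mathcal K)\subset\mathcal K$.

On integrable modules, $T_i(uv)=T_i(u)T_i(v)$ by [Lu, §37.1]. By Lemma 3.1, $K_0(\mathcal U)$ acts faithfully on the collection of all $K_0(\mathcal L_N)$. Thus $[\mathcal TX]=T_i[X]$. This also determines the powers of $q$ in (a).

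## 5. Comparison with reflection functors

Put $P_\nu=R_i(\beta)e(\nu)$ and $P'_\nu={}_iR(\beta)e(\nu)$. Write $\mathsf EY=e(i,*)Y$. Let $M_j$ be the largest $R_i$-quotient of the projective module $F^{(n)}F_j$. In this section $j,k\ne i$. We use the following results of [Mu, §§2.8, 3.2, 4.1].

**(M1)** We have $P_{j\nu}=R(\alpha_j)\circ P_\nu$ and an exact sequence
$$0\to P_\nu\circ R(\alpha_i)\to R(\alpha_i)\circ P_\nu\to P_{i\nu}\to0.$$
The first map moves the $i$-strand across the others. It is natural in the $R_i$-module and commutes with the dot on $R(\alpha_i)$. The mirror statements hold for $P'_{\nu j}$ and $P'_{\nu i}$.

**(M2)** The functor $S_i$ is an equivalence, and $[M_j]=T_i(f_j)$. The modules $Y_\nu=S_iP'_\nu$ are given functorially by
$$Y_\emptyset=\Bbbk,\qquad Y_{\nu j}=Y_\nu\circ M_j,\qquad Y_{\nu i}=\mathsf EY_\nu .$$
A dot on the last strand acts by the $j$-dot of $M_j$, respectively by $x_1$. A crossing of the last two strands acts as follows:

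- for colours $(i,i)$, by $\tau_1$ on $\mathsf E^2Y_\nu$;
- for colours $(i,j)$, by the canonical injection $\mathsf EY_\nu\circ M_j\to\mathsf E(Y_\nu\circ M_j)$;
- for colours $(j,k)$, by a fixed map $\sigma_{jk}:M_j\circ M_k\to M_k\circ M_j$.

Extend $\iota$ to modules of finite projective dimension by taking resolutions. By (U1),
$$\mathrm{HOM}^*(\iota X,\iota Y)=\mathrm{EXT}^*(X,Y)\otimes\Pi.$$
Let $\mathcal D\subset\mathcal K$ be the thick subcategory generated by the words $F_\nu$. Let $\mathcal D_i$ consist of those $X\in\mathcal D$ with $\mathrm{HOM}^*(F_\nu,X)=0$ whenever $\nu$ ends in $i$. Define ${}_i\mathcal D$ in the same way, using words beginning with $i$.

**Lemma 5.1.**

1. The objects $\iota P_\nu$ generate $\mathcal D_i$ as a thick subcategory. For $X\in\mathcal D_i$ we have $\mathrm{HOM}^*(F_\nu,X)=\mathrm{HOM}^*(\iota P_\nu,X)$. The mirror statements hold for ${}_i\mathcal D$.
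2. The objects $\iota(P_\nu)F^a$ generate $\mathcal D$ as a thick subcategory.
3. Let $Y$ be a finitely generated projective $R_i$-module. Then
$$\mathrm{HOM}^*(\mathcal D,\iota(Y)E)=0=\mathrm{HOM}^*(E\,\iota Y,\mathcal D),$$
and there is a map $g:E\,\iota Y\to\iota(Y)E$ with cone in $\mathcal D$.

*Proof.* Call a map between sums of words *special* if it is a linear combination of dotless diagrams built from crossings $F_lF\to FF_l$, with $l\in I$. The crossing $c:F_\mu F\to FF_\mu$ is special. It commutes with special maps, because the quiver Hecke braid relation has no correction term on colours $(l,i,i)$. We can therefore define complexes
$$L_\emptyset=1,\qquad L_{j\nu}=F_jL_\nu,\qquad L_{i\nu}=\mathrm{Cone}(c:L_\nu F\to FL_\nu).$$
By (M1), $L_\nu\simeq\iota P_\nu$. Its degree zero term is $F_\nu$, and all its other terms end in $i$.

Thus the cone of $F_\nu\to\iota P_\nu$ is left orthogonal to $\mathcal D_i$, while $\iota P_\nu\in\mathcal D_i$. These triangles give a semiorthogonal decomposition of $\mathcal D$, which proves (1). Part (2) follows from (M1) by induction on word length.

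The first vanishing in (3) follows by adjunction from $e(*,i)Y=0$. The second amounts to
$$\mathrm{EXT}^*(Y,R(\alpha_i)\circ Re(\mu))=0.$$
For finite-dimensional modules, $M\circ N$ is coinduced from $N\otimes M$ up to shift [LV, Theorem 2.2]. So $\mathrm{EXT}^*(Y,M\circ N)=0$ when $M$ is an $R(\alpha_i)$-module. A fixed degree of EXT involves only finitely many degrees of $M\circ N$. Passing to large finite-dimensional quotients therefore gives the required vanishing.

Finally, let $g$ be the mate of the map $\iota(Y)F\to F\iota Y$ from (M1). By naturality we may assume $Y=P_\nu$. On each term of $L_\nu$, the map $g$ is a composite of sideways crossings. By (U2), each of these has cone in $\mathcal D$. ∎

The next lemma is a case of Vera's resolutions [V2]. We include a short proof.

**Lemma 5.2.** $A_n\simeq\iota M_j$, compatibly with the $j$-dot.

*Proof.* Applying $\mathcal T$ to $EF_j\cong F_jE$ gives $FA_n\simeq q^cA_nF$ for some $c$. View $A_n$ as a complex of $R$-modules. Each of its cohomology modules $H$ then satisfies
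$$\mathrm{ch}(R(\alpha_i)\circ H)=q^c\,\mathrm{ch}(H\circ R(\alpha_i)).$$
So does $M_j$, since $[M_j]=T_i(f_j)=[A_n]$.

For a nonzero module $H$ satisfying this equation, let $s$ be maximal with $e(i^{n-s}ji^s)H\ne0$. Comparing coefficients of $i^{n-s}ji^{s+1}$ by the shuffle formula gives $q^c=q_i^{2s-n}$. Since $s=0$ for $M_j$, we have $s=0$ for every $H$. Hence $A_n\in\mathcal D_i$.

Both $F^{(n)}F_j\to A_n$ and $F^{(n)}F_j\to\iota M_j$ have cones left orthogonal to $\mathcal D_i$. So their targets are uniquely isomorphic under $F^{(n)}F_j$. Uniqueness gives compatibility with the dot. ∎

### Proof of (d): objects

We construct isomorphisms $\kappa_\nu:\mathcal T\iota P'_\nu\to\iota Y_\nu$ at all weights, by induction on length. To append $j$, use Proposition 4.5 and Lemma 5.2.

To append $i$, put $Y=Y_\nu$, which is projective over $R_i$, and $Z=\mathcal T\iota P'_{\nu i}$. By (M1) there is a triangle
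$$F\,\iota P'_\nu\to\iota(P'_\nu)F\to\iota P'_{\nu i}\xrightarrow{\ \delta\ }F\,\iota P'_\nu[1].$$
Applying $\mathcal T$, Proposition 4.3 and $\kappa_\nu$ gives a triangle
$$Z\xrightarrow{\ \bar\delta\ }E\,\iota Y\xrightarrow{\ f\ }\iota(Y)E\to Z[1].$$

We have $\mathrm{HOM}^*(F\iota P'_\nu,\iota P'_{\nu i})=0$, so $\mathrm{HOM}^*(E\iota Y,Z)=0$. Thus $f$ induces a bijection on $\mathrm{HOM}^*(E\iota Y,-)$. By Lemma 5.1(3), so does $g$. Hence $f$ and $g$ differ by an automorphism of their source, and $Z\in\mathcal D$.

By Lemma 5.1(3), $\bar\delta$ induces bijections on $\mathrm{HOM}^*(D,-)$ for all $D\in\mathcal D$. By adjunction and (U1), so does the mate $\epsilon:\iota\mathsf EY\to E\iota Y$ of the counit $R(\alpha_i)\circ\mathsf EY\to Y$. Define $\kappa_{\nu i}$ as the unique isomorphism with $\epsilon\kappa_{\nu i}=\bar\delta$.

### Proof of (d): morphisms

Both inductive steps are functorial. It therefore suffices to treat a dot on the last strand and a crossing of the last two strands. Dots are respected by Propositions 4.3 and 4.5, Lemma 5.2 and (M1).

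*Colours $(i,j)$.* The crossing identifies $\delta_\nu F_j$ with $\delta_{\nu j}$. The canonical injection identifies $\epsilon_Y\,\iota M_j$ with $\epsilon_{Y\circ M_j}$. So $\kappa$ respects this crossing, by its defining uniqueness property.

*Colours $(j,i)$.* Compose with the crossing of colours $(i,j)$. The result is a polynomial in dots, and the canonical injection can be cancelled. So this crossing is respected too.

*Colours $(i,i)$.* Let $L$ be the mirror resolution of $P'_\nu$, with crossing $c:FL\to LF$. Then $P'_{\nu ii}$ is resolved by
$$F^2L\xrightarrow{(-Fc,\ Fc\circ\tau L)}FLF\oplus FLF\xrightarrow{(L\tau\circ cF,\ cF)}LF^2 .$$
The last crossing lifts to the chain map with components $-\tau L$, $(u,v)\mapsto(v,0)$ and $L\tau$. Thus the double connecting map intertwines it with $\pm\tau$ on $F^2$.

For degree reasons, $\mathcal T(\tau)$ is a multiple of the crossing on $E^2$. Hence $\kappa$ carries the last crossing to a multiple of $\tau_1$. Since dots are respected, the nil-Hecke relation forces equality with $\tau_1$.

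*Colours $(j,k)$.* The lowest component of $\mathrm{HOM}(F_jF_k,F_kF_j)$ is one-dimensional. So $\mathcal T(\tau_{jk})$ is a nonzero multiple of $\iota\sigma_{jk}$.

It remains to remove these last scalars; compare [Mu, §5.3]. Fix the source weight, and let $\bar\nu$ be $\nu$ with all letters $i$ deleted. By construction, the scalar attached to a crossing in $\nu$ equals that of the corresponding crossing in $\bar\nu$.

On words without $i$, the scalars define an automorphism of $R(\beta)$ that fixes dots and idempotents. They therefore satisfy the Coxeter relations of the symmetric group, and equal $1$ on crossings of equal colours. So they define a functor from the action groupoid of words to $\Bbbk^\times$. This functor is trivial on the stabilizer of a sorted word, so its values have the form $b_{\nu'}/b_\nu$. Rescaling $\kappa_\nu$ by $b_{\bar\nu}^{\pm1}$ makes $\kappa$ natural. This proves (d). ∎

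Since $S_i$ is an equivalence, (d) and Lemma 5.1(1) give
$$\mathcal T_i({}_i\mathcal D)=\mathcal D_i. \tag{6}$$
In particular $\mathcal T_i^{-1}(F_j)\in\mathcal K$. Adjunction and Proposition 4.3 handle the other generators. So $\mathcal T_i$ restricts to an autoequivalence of $\mathcal K$, which proves (a).

## 6. The braid relations

For $X\in\mathcal D$, let $\mathrm{Pre}(X)\subset\mathsf Q_+$ be the set of weights of prefixes of words $\nu$ with $\mathrm{HOM}^*(F_\nu,X)\ne0$. Here $\mathsf Q_+$ is the positive root cone. Say that $X$ is *concentrated in degree zero* if all the spaces $\mathrm{HOM}^*(F_\nu,X)$ lie in cohomological degree zero.

**Lemma 6.1.** For $X\in{}_i\mathcal D$,
$$\mathrm{Pre}(\mathcal T_iX)\subset s_i\mathrm{Pre}(X)+\mathbb N\alpha_i.$$
If $X$ is concentrated in degree zero, so is $\mathcal T_iX$.

*Proof.* Suppose that $\mathrm{HOM}^*(F_\mu F_\nu,\mathcal T_iX)\ne0$, where $\mu$ has weight $\gamma$. By Lemma 5.1(2), we may replace $F_\mu$ by some $\iota(P)F_i^a$, where $P$ is a projective $R_i(\gamma-a\alpha_i)$-module. We may then replace $F_i^aF_\nu$ by some $\iota(\tilde P)F_i^b$ in the same way.

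Since $\mathcal T_iX\in\mathcal D_i$, we must have $b=0$. Applying $\mathcal T_i^{-1}$ and (6) shows that $s_i(\gamma-a\alpha_i)\in\mathrm{Pre}(X)$.

The last assertion follows from Lemma 5.1(1) and
$$\mathrm{HOM}^*(F_\nu,\mathcal T_iX)=\mathrm{HOM}^*(\iota S_i^{-1}P_\nu,X).\qquad∎$$

**Lemma 6.2.** Let $\mathcal T_w$ be the composite along a reduced word of $w$, and suppose $ws_k>w$. Then $X=\mathcal T_w(F_k)$ lies in $\mathcal D$ and is concentrated in degree zero. If $w\alpha_k=\alpha_l$, then $X\simeq F_l$, with no shift.

*Proof.* Put $u=ws_k$. We prove the first assertion together with $u^{-1}\mathrm{Pre}(X)\subset-\mathsf Q_+$, by induction on length. The case $w=1$ is clear.

If $s_iu>u$, then $u^{-1}\alpha_i$ is positive. Hence $\alpha_i\notin\mathrm{Pre}(X)$, that is, $X\in{}_i\mathcal D$. The inductive step follows from (6), Lemma 6.1 and the identity
$$(s_iu)^{-1}(s_i\gamma+a\alpha_i)=u^{-1}\gamma-a\,u^{-1}\alpha_i .$$

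Now suppose $w\alpha_k=\alpha_l$. Then $X$ is a bounded complex of graded free $\Bbbk[x]\otimes\Pi$-modules, which we may take to be minimal. If it had two nonzero terms, a map from its first term to its last with an invertible matrix entry would give a nonzero self-extension of positive degree. This is impossible, because $F_k$ has none.

So $X$ has one term. That term is indecomposable and lies in degree zero. Its grading shift is zero because $T_w(f_k)=f_l$ [Lu, Chapter 39]. ∎

**Proposition 6.3.** If $s_is_j$ has finite order $h$, then
$$\Theta_i\Theta_j\cdots\simeq\Theta_j\Theta_i\cdots$$
in $\widehat{\mathcal K}$, with $h$ factors on each side.

*Proof.* Write the two reduced expressions of the longest element as $ws_k=s_lw$. Then $w\alpha_k=\alpha_l$. By Lemma 6.2 and adjunction, $\mathcal T_w$ sends $F_k,E_k$ to $F_l,E_l$ without shifts. By the Krull–Schmidt property, the same holds for divided powers.

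The complex $\Theta_w\Theta_k\Theta_w^{-1}$ therefore has columns $\Theta_w\Theta_k^r\Theta_w^{-1}$ that deformation retract onto the single terms $\Theta_l^r$. Apply the homological perturbation lemma to the differential between the columns. This differential raises $r$ by one, so the perturbation series is finite in each matrix entry.

We obtain an equivalent complex with $\Theta_l^r$ in degree $r$. It is invertible, so it is isomorphic to $\Theta_l$ by Lemma 4.1. Hence $\Theta_w\Theta_k\simeq\Theta_l\Theta_w$. ∎

## 7. Coherence

At each weight, the isomorphism $\phi$ of Proposition 6.3 is unique up to a scalar. We normalize these scalars by evaluating on extremal objects. The strategy follows Rouquier's rigidification of the braid complexes of Soergel bimodules [R1].

### Step 1: extremal objects

Let $B_i1_\mu$ be $F_i^{(\mu_i)}1_\mu$ if $\mu_i\ge0$, and $E_i^{(-\mu_i)}1_\mu$ otherwise. Write $B_{\mathbf i}$ for the product along a word $\mathbf i$. By (U3), $1_\mu$ is a summand of $B_iB_i1_\mu$. For each $\mu$ with $\mu_i>0$, fix a projection onto this summand.

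Let $\mathcal V(\lambda)$ be the quotient of $\mathcal U1_\lambda$ by the left ideal generated by all objects
$$E_i1_\mu B_{\mathbf i}\quad(\mu_i\ge0),\qquad F_i1_\mu B_{\mathbf i}\quad(\mu_i\le0).$$
It is integrable. We claim that the image $v$ of $1_\lambda$ is nonzero.

Suppose that $1_\mu$ is a summand of $YG$, and apply (2) with $c=1$. The degrees in (U3) give two conclusions.

- $G$ cannot be $E_i1_\mu$ with $\mu_i\ge0$, or $F_i1_\mu$ with $\mu_i\le0$. In these cases $g\in\mathrm{END}(G^*)$ would have negative degree.
- If $G=B_i1_\mu$, then $g$ is nonzero of degree zero, hence invertible. So $G^*$ is a summand of $Y$, and $1_{s_i\mu}$ is a summand of $GY$.

If $v=0$, then $1_\lambda$ is a summand of a left multiple of one of the generating objects. By the second conclusion we can rotate all its factors $B$ to the left. This contradicts the first conclusion, so $v\ne0$.

By (U3), $\Theta_{\mathbf i}v=B_{\mathbf i}v$ up to shift, and $B_iB_iB_{\mathbf i}v\cong B_{\mathbf i}v$. Together with Proposition 6.3, this shows that $B_{\mathbf i}v$ depends, up to isomorphism and shift, only on the image $x\in W$ of $\mathbf i$. Fix a representative $v_x$. Since Rickard complexes are equivalences, $\mathrm{End}(v_x)=\Bbbk$.

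A *frame* on a coset $W_Jw$ is a choice of isomorphisms
$$\gamma_{i,x}:B_iv_x\to v_{s_ix}\qquad(i\in J,\ x\in W_Jw).$$

### Step 2: standard frames on finite cosets

Suppose that $W_J$ is finite. Choose $w$ in the coset so that $\Lambda=w\lambda$ is $J$-dominant. For $\mu\in W_J\Lambda$, let $G_\mu=B_{\mathbf i}1_\Lambda$, where $\mathbf i$ is a reduced word in $W_J$ carrying $\Lambda$ to $\mu$. This is a product of divided powers of $F$'s.

Its class in $U_q^-$ is independent of $\mathbf i$ and belongs to the canonical basis [Lu, §§28.1, 39.3]. By the categorification theorem [KL], the different choices give isomorphic projective $R$-modules. Their graded endomorphism rings have dimension in $1+q\mathbb N[[q]]$. Identify them by the unique isomorphisms that preserve the lowest degree vector $1$ under one fixed functor $\mathrm{Pol}$. These identifications are transitive and respect products.

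We obtain split surjections $B_iG_\mu\to G_{s_i\mu}$ in $\mathcal U$. For $\mu_i\ge0$, use the identification just made. For $\mu_i<0$, use $G_\mu=B_iG_{s_i\mu}$ and the projection fixed in Step 1. These maps become isomorphisms on $v_w$.

Call a frame *standard* if it is obtained from these maps through some isomorphisms $v_x\cong G_{x\lambda}v_w$. This notion is independent of $w$, since the stabilizer of $\Lambda$ in $W_J$ is generated by simple reflections. Standard frames have two properties.

- They form one orbit under rescaling the objects $v_x$.
- They restrict to standard frames on subcosets, because the identifications respect products.

### Step 3: normalizing $\phi$

A frame identifies $\Theta_{\mathbf i}v_x$, up to shift, with the object $v_{x'}$ at the end of the path $\mathbf i$. Let $\mathbf i,\mathbf j$ be the two sides of a braid relation, with common image $w_J$. We claim that $\phi1_\mu$ can be rescaled to respect these identifications for every standard frame on $W_Jx$, and for all $\lambda,x$ with $x\lambda=\mu$.

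Step 2 gives split surjections
$$a:B_{\mathbf i}G_\mu\to G_{w_J\mu},\qquad a':B_{\mathbf j}G_\mu\to G_{w_J\mu}.$$
Choose a section $s$ of $a$, and let $\phi_0:B_{\mathbf i}\to B_{\mathbf j}$ be the relevant matrix entry of $\phi$. Up to a sign from the cohomological shifts, which depends only on $\mu$, the discrepancy is
$$a'\circ(\phi_0G_\mu)\circ s\in\mathrm{End}(G_{w_J\mu})=\Bbbk .$$
This scalar is nonzero. It is computed in $\mathcal U$, independently of $\lambda$, $x$ and the frame. This proves the claim, and we normalize $\phi$ accordingly.

### Step 4: a frame on all of $W$

The Davis complex of $W$ has a cell of dimension $|J|$ for each finite coset $W_Jw$. It is contractible [Da, Chapter 8].

Choose a standard frame on every edge. On each cell $C$, the resulting frame differs from a standard one by a $\Bbbk^\times$-valued 1-cochain $a_C$, unique up to a coboundary. By Step 2, the coboundaries $da_C$ glue to a 2-cocycle on the Davis complex.

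By contractibility, this cocycle is $db$ for some 1-cochain $b$. Correcting the edge frames by $b^{-1}$ gives a frame on $W$ that is standard on every 2-cell.

### Step 5: conclusion

Fix adjoint equivalence data for $\Theta_i$ and $\Theta_i^{-1}$. Extend the frame to inverse generators by
$$\Theta_i^{-1}v_{s_ix}\xrightarrow{\ \gamma_{i,x}^{-1}\ }\Theta_i^{-1}\Theta_iv_x\cong v_x .$$
For every word $\mathbf b$ in the braid generators and their inverses, the frame now identifies $\Theta_{\mathbf b}v$ with a shift of some $v_x$. Cancellations respect these identifications, by the zigzag identities. The normalized braid moves respect them, by Steps 3 and 4.

A sequence of such moves from $\mathbf b$ to itself gives an automorphism of $\Theta_{\mathbf b}1_\lambda$. This automorphism is a scalar, because the complex is invertible. It acts as the identity on the nonzero object $\Theta_{\mathbf b}v$, so the scalar is $1$.

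Any two words for the same braid therefore give canonically isomorphic complexes in $\widehat{\mathcal K}$. These isomorphisms are transitive and compatible with concatenation. Choosing a word for each braid gives complexes $\Theta_b$ and associative isomorphisms $\Theta_b\Theta_{b'}\cong\Theta_{bb'}$.

By (a), conjugation by $\Theta_b$ preserves $\mathcal K$. This proves (b). The action of $\widehat{\mathcal K}$ on integrable 2-representations gives (c). ∎
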